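\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\proclaim}[2]{\medbreak\noindent{\bf #1} {\sl #2}\medbreak}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Dimension of the failure of Collet-Eckmann]
{Hausdorff dimension of the failure of the Collet-Eckmann condition
in the quadratic family}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the finitely renormalizable real quadratic maps which are
neither regular nor Collet-Eckmann form a set of Hausdorff dimension exactly
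$1/2$. After a $K$-quasisymmetric reparametrization the dimension is at most
$K^2/(K^2+1)$. The upper bounds follow from a sharp Diophantine criterion for
the Collet-Eckmann condition.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

Let $f_a(x)=a-x^2$, $a\in[-1/4,2]$. The parameter $a$ is \emph{regular} if
$f_a$ has a cycle with multiplier in $(-1,1)$, and \emph{Collet-Eckmann} if
$$
\liminf_{n\to\infty}\frac{\ln|Df_a^n(a)|}{n}>0.
$$

Lyubich \cite{L3} proved that almost every parameter is regular or
stochastic. Avila and Moreira \cite{AM1} replaced stochastic by
Collet-Eckmann. In \cite{AM2} (see also \cite{AM3}) they showed that the
exceptional set stays null under every quasisymmetric change of parameter,
which lets the result pass to other families through the holonomy of
\cite{ALM}.

The exceptional set has two parts. One is the set $\II$ of infinitely
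renormalizable parameters, whose quasisymmetric images are null by
renormalization theory \cite{L3,ALM}. The parameter exclusion of
\cite{AM1,AM2} deals with the other part,
$$
\EE=\{a\notin\II:\ a\text{ is neither regular nor Collet-Eckmann}\}.
$$
That $\EE$ is null was later extended to higher degree by Avila, Lyubich and
Shen \cite{ALS}. Gao and Shen \cite{GS} showed by real methods that almost
every summable parameter is Collet-Eckmann. These are statements about
measure, and we know of no earlier published bound below $1$ for the
dimension of $\EE$. Here we compute this dimension, and show that no
quasisymmetric map raises it to $1$.

\proclaim{Theorem A.}{The set $\EE$ has Hausdorff dimension $1/2$. For every
$K$-quasisymmetric map $h:\R\to\R$,
$$
\dim_H h(\EE)\le\frac{K^2}{K^2+1}.
$$}

Together with the known result on $\II$, this implies Theorem A of
\cite{AM2}. Since $\dim_H\II\ge1/2$ by \cite{L4}, it also shows that the
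whole exceptional set has the same dimension as $\II$. We prove nothing new
about $\II$ itself. (To our knowledge Avila and Moreira have announced that
$\dim_H\II<1$, in unpublished work which we do not use.) We do not claim
that the bound is sharp for $K>1$.

The upper bounds come from a criterion which involves only the position of
$a$ among the regular parameters. Let $\Reg_n$ be the set of regular
parameters whose attracting cycle has period at most $n$. For non-regular
$a$, let $d_n=d_n(a)$ be the distance from $a$ to $\Reg_n$. The numbers
$\ln(1/d_n)$ with $d_n>0$ are the \emph{marks} of $a$. Let $\ell_L(T)$ be the
measure of the set of points of $[0,T]$ at distance more than $L$ from every
mark, and put
$$
\theta(a)=\lim_{L\to\infty}\limsup_{T\to\infty}\frac{\ell_L(T)}{T}.
$$
A long gap between marks is the analogue of a large partial quotient, and
$\theta(a)$ is the upper density of the scales lying in such gaps.

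\proclaim{Theorem B.}{If $a$ is neither regular nor infinitely
renormalizable and $\theta(a)<1/2$, then $a$ is Collet-Eckmann. The constant
$1/2$ cannot be increased.}

\section{General definitions}

\subsection{Notation}

We write $B_\delta=(-\delta,\delta)$, and $\D(z,r)$ for a round complex disk.
The letters $C,c$ denote positive constants which may change from line to
line. They may depend on the map under consideration, but not on times or
levels. A \emph{segment} is a piece of orbit $y_0,\dots,y_t$ in the invariant
interval.

\subsection{The critical orbit}

Let $\xi_n(\lambda)=f_\lambda^n(0)$, $\lambda\in\C$. A \emph{center} is a
real parameter for which $0$ is periodic. For fixed $a$ we write $f=f_a$ and
$x_n=\xi_n(a)$, and we let $e_n\ge d_n$ be the distance from $a$ to the
centers of period at most $n$. If $a$ is not a center we set
$$
D_n=Df^{n-1}(x_1),\qquad
S_n=\sum_{k=1}^n\frac1{|D_k|},\qquad
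A_n=1+\sum_{k=1}^{n-1}\frac{|D_k|}{|x_k|}.
$$
We say that $a$ is \emph{summable} if $S_\infty<\infty$.

\subsection{Quasisymmetric maps}

As in \cite{AM2}, a homeomorphism $h$ of $\R$ is $K$-quasisymmetric if it has
a real-symmetric $K$-quasiconformal extension to $\C$. We use only the
standard consequence that, for intervals $J\subset I$,
\begin{equation}\label{qs}
\frac1{C_K}\left(\frac{|J|}{|I|}\right)^K\le\frac{|h(J)|}{|h(I)|}\le
C_K\left(\frac{|J|}{|I|}\right)^{1/K}.
\end{equation}

\section{Real quadratic maps}

Let $\FF$ be the set of parameters outside $\II$ whose critical point is
recurrent and not periodic. For $a\in\FF$ all cycles are repelling.

\subsection{Known results}

\begin{description}

\item[F1] Regular parameters are dense \cite{GSw,L1}. Each component of the
regular set has constant period and contains a center of that period, and
every parameter with a neutral cycle is an endpoint of a component
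\cite{DH}. A center is determined by its kneading sequence \cite{MT}. Hence
two centers of equal period are separated by a center of lower period.

\item[F2] If $f^n:J\to I$ is a diffeomorphism, its inverse extends
univalently to $(\C\setminus\R)\cup I$, so the Koebe estimates apply.
Moreover $|Df^n|$ has no local minimum inside $J$ (the Minimum Principle).
See \cite{MvS}.

\item[F3] If all cycles are repelling, then for every $\delta>0$ there are
$c,\chi>0$ such that $|Df^t(y_0)|\ge ce^{\chi t}$ whenever
$y_0,\dots,y_{t-1}\notin B_\delta$. See \cite{MvS}.

\item[F4] If the Lyapunov exponents of the cycles have a positive lower
bound, then $f$ is Collet-Eckmann \cite{NS}.

\item[F5] If $a\in\FF$ is summable, then $\sum_{k\ge1}1/D_k\ne0$ \cite{Le}.

\item[F6] Let $a\in\FF$ with $|D_n|\to\infty$, and let $r>1$. For all small
$\eps$ and all $s\ge1$, every component of $f^{-s}(B_{\sqrt{r\eps}})$ at
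distance less than $\eps$ from $x_1$ has length at most $\eps$
\cite[Theorem 1]{BRSS}.

\end{description}

We also need two elementary lemmas, for $a\in\FF$. The first goes back to
Guckenheimer \cite{G}. The second is a form of Tsujii's distortion estimate
\cite{T}.

\begin{lemma}\label{closest}
If $|y_t|\le|y_i|$ for $0\le i<t$, then $|Df^t(y_0)|\ge1$.
\end{lemma}

\begin{proof}
Cutting at successive closest approaches to $0$, we may assume
$|y_t|\le|y_0|<|y_i|$ for $0<i<t$. Whenever $|f^t(b)|=|b|$, one of $\pm b$ is
periodic, so $|Df^t(b)|>1$. We may therefore assume that $y_0$ lies in a
component $J$ of the open set $\{y:|f^t(y)|<|y|<|f^i(y)|,\ 0<i<t\}$. The map
$f^t$ is a diffeomorphism on $J$. Let $b$ be an endpoint of $J$. If
$|f^i(b)|=|b|$ for some $0<i<t$, then $|f^j(b)|$ is periodic in $j$ with
minimum $|b|$. So in all cases $|f^t(b)|=|b|$, and the Minimum Principle
concludes.
\end{proof}

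\begin{lemma}\label{shadow}
Let $z_{k+1}=f_\lambda(z_k)$ be a complex orbit, and let
$\eta=|z_1-x_1|+|\lambda-a|(S_n-1)$. If $\eta A_n\le1/4$, then
$|z_k-x_k|\le2\eta|D_k|$ for $k\le n$. In particular:
\begin{enumerate}
\item $e_n\ge1/(4S_nA_{n+1})$;
\item if $y^2\le1/(4A_n)$, then $1/2\le|Df^{k-1}(f(y))/D_k|\le2$ for
$k\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $v_k=(z_k-x_k)/D_k$ satisfy
$$
v_{k+1}=v_k\left(1+\frac{v_kD_k}{2x_k}\right)+\frac{\lambda-a}{D_{k+1}},
$$
so $|v_k|\le\eta e^{\eta A_k}\le2\eta$ by induction. For (1), take
$z_1=\lambda$ with $|\lambda-a|\le1/(4S_nA_{n+1})$. Then
$|z_k-x_k|\le|x_k|/2$ for $k\le n$. For (2), take $\lambda=a$ and $z_1=f(y)$.
Then $\sum_{k<n}|z_k/x_k-1|\le1/2$.
\end{proof}

\subsection{Principal nest}

Let $a\in\FF$. A symmetric open interval is \emph{nice} if the orbit of its
boundary never enters it. The components of the domain of its first return
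map are the \emph{return domains}, and the one containing $0$ is
\emph{central}.

We index the principal nest by central cascades. Given a nice interval
$I_l=(-w_l,w_l)$, let $I_l^0$ be its central domain, $m_l$ the first return
time of $0$, and $g=f^{m_l}|_{I_l^0}$. Put $T_0=I_l$, and put
$T_{k+1}=g^{-1}(T_k)$ as long as $g(0)\in T_k$. Below the last
renormalization this process stops: there is $N=N_l\ge1$ with
$g(0)\in T_{N-1}\setminus T_N$. We set $I_{l+1}=T_N$.

\subsection{Parameter partition}

We use Lyubich's puzzle and parapuzzle in the following form. Items P1--P3
describe the construction of \cite[\S3]{L2}, and P4 follows from
\cite[Theorem III]{L1} and \cite[Theorem A, \S4]{L2}. These results hold for
full unfolded quadratic-like families, so they cover finitely renormalizable
parameters; see also \cite[\S4.2]{AM4}.

\proclaim{Puzzle and parapuzzle.}{Let $a\in\FF$. The nest can be chosen so
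that for large $l$ there are Jordan disks $W_l\supset W_l^0\supset W_{l+1}$,
symmetric in both axes, with real traces $I_l,I_l^0,I_{l+1}$, and
real-symmetric Jordan disks of parameters
$\Delta_{l-1}\supset\Lambda_l\supset\Delta_l\ni a$, with the following
properties.}

\begin{description}

\item[P1] For each return domain $I$ of $I_l$, with return time $r$, there is
an \emph{entry disk} $P$, with $f(I)\subset P\subset f(W_l)$, which $f^{r-1}$
maps conformally onto $W_l$. Two entry disks are equal or disjoint. The entry
disk $P^0\ni x_1$ lies in a disk $\hat P\subset f(W_l)$ which $f^{m_l-1}$ maps
conformally onto $W_{l-1}$. An entry disk $P$ which meets $\hat P$ is
contained in it, and $\md(\hat P\setminus P)\ge\md(W_{l-1}\setminus W_l)$.

\item[P2] Over $\Lambda_l$ the boundaries of $W_{l-1}$, $W_l$, $\hat P$ and
the entry disks move holomorphically, preserving the symmetries, the
inclusions, the disjointness and the conformal maps above. Write $X[\lambda]$
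for the continuation of $X$. For $\lambda\in\Lambda_l$ the critical value
$\lambda$ lies in $\hat P[\lambda]$. The function $\xi_{m_l}$ has exactly one
zero in $\Lambda_l$, counted with multiplicity, and
$\xi_{m_l}(\lambda)\in\partial W_{l-1}[\lambda]$ on $\partial\Lambda_l$. We
have $\Delta_l=\{\lambda\in\Lambda_l:\xi_{m_l}(\lambda)\in W_l[\lambda]\}$.
For real $\lambda$, the two real points of $\partial W_l[\lambda]$ are
preimages of a repelling cycle.

\item[P3] The boundary of $W_l^0$ moves holomorphically over $\Delta_l$,
avoiding $0$. If $N_l=1$ then $W_{l+1}=W_l^0$. If $N_l>1$ then
$\Lambda_{l+1}$ lies in the disk
$\Pi_l=\{\lambda\in\Delta_l:\xi_{m_l}(\lambda)\in W_l^0[\lambda]\}$.

\item[P4] The moduli of $W_l\setminus W_l^0$, $\Delta_l\setminus\Delta_{l+1}$
and $\Delta_l\setminus\Pi_l$ tend to infinity.

\end{description}

In particular $|I_l^0|/|I_l|\to0$, and so
\begin{equation}\label{few}
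l=o(\ln(1/w_l)).
\end{equation}
From now on all levels $l$ are large, and $o(1)$ refers to $l\to\infty$.

\subsection{Strategy}

In \S\ref{dimension} we bound the dimension of the sets $\{\theta\ge t\}$.
In \S\ref{phase} and \S\ref{parameter} we show that a parameter in $\FF$ with
$\theta<1/2$ is summable. Central cascades of any length must be allowed
here, since a null set can no longer be discarded. In \S\ref{hyperbolicity}
we pass from summability to the Collet-Eckmann condition.

\section{Marks and dimension}\label{dimension}

The next argument is of the kind used for mean porous sets \cite{KR}.

\begin{lemma}\label{dim}
If $h$ is $K$-quasisymmetric and $0<t<1$, then
$$
\dim_H h(\{\theta\ge t\})\le\frac{K^2(1-t)}{K^2(1-t)+t}.
$$
\end{lemma}

\begin{proof}
Let $b$ be a large integer and $L=\ln b$. Consider the tree of $b$-adic
subintervals of $[-1,2)$ of length at most $1$. We ignore their endpoints,
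which are countable.

If an interval $\omega$ of the tree contains regular parameters, let $k$ be
minimal with $\Reg_k\cap\omega\ne\emptyset$. By F1 at most one component of
$\Reg_k$ is contained in $\omega$, so $\omega\cap\partial\Reg_k$ has at most
four points. Call a child of $\omega$ \emph{special} if it is within distance
$|\omega|/b$ of one of these points or of $\partial\omega$. There are at most
$30$ special children. Define a measure $\nu$ as follows. Each unit interval
has mass $1$. Half of the mass of $\omega$ is shared among all its children
$\omega'$ in proportion to $|h(\omega')|$, and the other half is shared
equally among the special ones.

Let $\theta(a)\ge t$, and let $\omega_n\ni a$ have length $b^{-n}$. Call $n$
\emph{quiet} if $[nL,(n+1)L]$ contains no mark of $a$. The quiet integers
have upper density at least $t$. By F1, $\omega_n$ contains regular
parameters, and the corresponding $k$ satisfies $d_k(a)\le b^{-n}$. If $n$ is
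quiet it follows that $d_k(a)\le b^{-n-1}$, so $\omega_{n+1}$ is special.

Let $X_n$ and $Y_n$ be the sums of $\ln(|h(\omega_i)|/|h(\omega_{i+1})|)$
over the non-quiet and the quiet $i<n$ respectively. Then
$$
-\ln\nu(\omega_n)\le X_n+n\ln60,\qquad -\ln|h(\omega_n)|=X_n+Y_n+O(1).
$$
By (\ref{qs}) each term of these sums lies in $[L/K-C,KL+C]$. Let $s$ exceed
the bound in the statement. If $b$ is large, depending only on $K,t,s$, we
get $|h(\omega_n)|^s\le\nu(\omega_n)$ for infinitely many $n$. The maximal
intervals with this property and of length below any given number are
disjoint and cover $\{\theta\ge t\}$. So the image of this set has finite
$s$-dimensional Hausdorff measure.
\end{proof}

\section{Derivatives in the principal nest}\label{phase}

In this section and the next, $a\in\FF$.

\subsection{Return branches}

Let $w_{l+1}\le\delta\le w_l/2$, and let $x\in B_\delta$ have first return
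time $t$ to $B_\delta$. The return is \emph{immediate} if $x\in I_l^0$ and
$t=m_l$.

\begin{lemma}\label{branch}
In this situation $f^{t-1}$ maps an interval $J\ni f(x)$ diffeomorphically
onto $I_l$. If the return is not immediate, then
$$
|Df^{t-1}(f(x))|\ge\frac{w_l}{8\delta^2}.
$$
\end{lemma}

\begin{proof}
Pull $I_l$ back along the orbit. As $I_l$ is nice, a pullback lies in a
return domain at the intermediate visits to $I_l$, and is disjoint from $I_l$
at the other intermediate times. The intermediate visits take place in the
sets $T_k\setminus T_{k+1}$, $0\le k<N_l$. For $k\ge1$ the map $g$ sends this
set into $T_{k-1}\setminus T_k$, so it moves points away from $0$. Hence the
last intermediate visit, if there is one, is in a non-central domain. Going
backwards, the pullback at each intermediate visit lies in a non-central
domain or is a $g$-preimage of the next one. So it lies in one of the sets
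$T_k\setminus T_{k+1}$ and avoids $0$. This proves the first claim.

The point $w_{l+1}$ and its iterates never belong to a non-central domain.
So $f(w_{l+1})\notin J$ if the return is not immediate. Since
$|f(x)-f(w_{l+1})|\le\delta^2$, the Koebe $1/4$ Theorem on
$\D(f^t(x),w_l/2)$ gives the estimate.
\end{proof}

Apply the lemma at level $l-1$ with $\delta=w_l$. It shows that every branch
of the first return map to $I_l$ is $f$ followed by a diffeomorphism which
extends onto $I_{l-1}$, and so has distortion $1+o(1)$. The return of $0$ is
not immediate, so
\begin{equation}\label{Dw}
|D_{m_l}|\,w_l\to\infty.
\end{equation}
Let $m=m_l$. The pullbacks $U_k\ni x_k$ of $U_m=I_l$, $1\le k\le m$, are
pairwise disjoint, and $f^{m-k}$ has small distortion on $U_k$. Thus
$|D_k|\le|D_m||U_k|/w_l$, and for $k<m$ the function $|x|$ varies by a
bounded factor on $U_k$. Comparing $\sum_{k<m}|U_k|/|x_k|$ with
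$\int_{w_l}^2dx/x$, we get
\begin{equation}\label{Am}
A_{m+1}\le C\,\frac{|D_m|}{|x_m|}\ln\frac1{w_l}.
\end{equation}

\subsection{The central branch}

In the coordinate $u=-D_mx$, the map $g$ becomes an even map
$$
G(u)=\mu_l+(1+o(1))u^2,\qquad\mu_l=-D_mx_m=D_{m+1}/2.
$$
By F2 and (\ref{Dw}), $G-\mu_l\to u^2$ in $C^2$ on compact sets. We call the
level $l$ \emph{narrow} if $0<\mu_l<9/10$.

At a narrow level $G$ has no fixed point in $[0,1]$, since the critical orbit
would converge to the smallest one. Hence $\mu_l\ge1/5$ and
$$
\gamma_l=\min_{0\le u\le1}(G(u)-u)\in(0,1).
$$

At the other levels we put $\gamma_l=1$. There, every value of $g$ outside
$I_{l+1}$ has coordinate $|u|\ge9/10$. This is clear if $\mu_l\ge9/10$. If
$\mu_l<0$, then $G$ has a fixed point $u>9/10$, and it lies in $I_{l+1}$
because $g$ moves the points of $I_l^0\setminus I_{l+1}$ outwards.

\subsection{Estimating sums}

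Summability is deduced from the decay of scaling factors in \cite{MN,BSS}. We
need a quantitative version which holds across all cascades. The induction on
scales resembles that of \cite[\S3]{GS}.

\begin{lemma}\label{sums}
We have $S_{m_l}\le C^l\prod_{k<l}\gamma_k^{-2}$. If there is $\eta>0$ such
that $|\mu_l|\ge w_l^{-\eta}$ for all large $l$, then $a$ is summable.
\end{lemma}

\begin{proof}
For $\delta'\le\delta$ let
$$
\sigma(\delta,\delta')=\sup_{x\in B_\delta}\
\sum_{0\le k<t}\frac1{|Df^k(f(x))|},
$$
where $t\in[1,\infty]$ is the first time with $f^t(x)\in B_{\delta'}$. Put
$\sigma(\delta)=\sigma(\delta,\delta)$, which is finite by F3. Clearly
$S_{m_l}\le\sigma(w_l)$.

If $y\in B_\delta$ first returns to $B_\delta$ at time $r$, call
$|Df^r(f(y))|$ the \emph{multiplier} of this return. Let $Y_i(x)$ be the
product of the first $i$ multipliers along the orbit of $x$, with $Y_0=1$,
counting only the returns before time $t$. By the chain rule,
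\begin{equation}\label{factor}
\sigma(\delta')\le\sigma(\delta,\delta')\le
\sigma(\delta)\,\sup_x\sum_iY_i(x)^{-1}.
\end{equation}
We call the last supremum the \emph{cost} of the step $\delta\to\delta'$.

Write $D=|D_{m_l}|$. We descend from $w_l$ to $w_{l+1}$ as follows. The first
step is $w_l\to w_l/16$. At a narrow level, one step is
$1/D\to\max\{w_{l+1},1/(5D)\}$. All other steps are halvings, shortened if
necessary to stop at $1/D$ (at a narrow level) or at $w_{l+1}$.

\emph{The first step has bounded cost.} A non-central domain has $f$-image of
length at most $w_l^2$. With (\ref{Dw}) and small distortion, this shows that
the first multiplier is at least $1/8$. Now rescale $I_l$ to $(-1,1)$ and let
$R$ be the return map. The later returns start at points with $|y|\ge1/16$,
which lie in non-central domains. On such a domain $\pm(\alpha,\beta)$ we
have $R(y)=\phi(y^2)$, where $\phi:(\alpha^2,\beta^2)\to(-1,1)$ has
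distortion $1+o(1)$. Therefore $R'(y)^2\ge15y^2$ and
$$
1-R(y)^2\le(1+o(1))\,\phi'(y^2)^2(y^2-\alpha^2)(\beta^2-y^2)
\le0.3\,R'(y)^2(1-y^2).
$$
Let $\epsilon=1/256\le y^2$. Considering $y^2\le1/2$ and $y^2\ge1/2$
separately, we obtain
$$
R'(y)^2(1+\epsilon-y^2)\ge2(1+\epsilon-R(y)^2).
$$
So $|DR^i|\ge c\,2^{i/2}$ along these orbits. The multiplier at $y$ is
$|R'(y)R(y)/y|$, and hence $Y_i\ge c\,2^{i/2}$.

\emph{The product of the costs of the halvings is bounded.} The returns
counted land outside $B_{\delta/2}$. By Lemma \ref{branch}, the non-immediate
ones have multiplier at least $w_l/(8\delta)\ge2$. The immediate ones land at
$|u|\ge9/10$. (At a narrow level this is because either $\delta'\ge1/D$, or
$\delta\le1/(5D)$ and there are none.) Their multiplier is
$(2+o(1))|u|\ge\max\{3/2,D\delta/2\}$, and they occur only if
$D\delta\ge9/10$. If all multipliers of a step are at least $r>1$, its cost
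is at most $(1-1/r)^{-1}$. Here $r\ge3/2$, and the sum of $1/r$ over the
halvings is bounded.

\emph{The remaining step at a narrow level costs at most $C\gamma_l^{-2}$.}
Non-immediate returns have multiplier at least $Dw_l/20$, which tends to
infinity. They cut the orbit into runs $u_0,\dots,u_k$ of immediate returns,
with $u_{i+1}=G(u_i)$. By symmetry assume $u_0\ge0$. Then
$u_0<\dots<u_k<1$ and $k\le1/\gamma_l$. By convexity
$G'(u_i)\ge(u_{i+1}-u_i)/(u_i-u_{i-1})$. So for $1\le j\le k$, the product of
the first $j$ multipliers of the run is
$$
(1+o(1))\prod_{i=1}^jG'(u_i)\ge\frac{G(u_j)-u_j}2\ge\frac{\gamma_l}2.
$$
If another run follows, then $G(u_k)\ge1$, which forces
$G(u_k)-u_k\ge1/20$. Thus $Y_i$ at least doubles from the start of one run to
the start of the next, and the claim follows.

Altogether $\sigma(\delta,\delta')\le C\gamma_l^{-2}\sigma(w_l)$ for every
step of level $l$. This proves the first assertion.

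Suppose now that $|\mu_l|\ge w_l^{-\eta}$. Only finitely many levels are
narrow, so $\sigma(\delta,\delta')\le C^l$. Consider a step for which the
first return times $t,t'$ of $0$ to $B_\delta,B_{\delta'}$ differ. Then
$$
S_{t'}-S_t\le\sigma(\delta,\delta')/|D_{t+1}|.
$$
For one such step of level $l$ we have $t=m_l$ and $|D_{t+1}|=2|\mu_l|$. The
others are halvings with $t>m_l$, and Lemmas \ref{branch} and \ref{closest}
give $|D_{t+1}|\ge\max\{w_l/(8\delta),D\delta\}$. The sum of $1/|D_{t+1}|$
over them is at most $C(Dw_l)^{-1/2}\le C|\mu_l|^{-1/2}$. Hence
$S_{m_{l+1}}-S_{m_l}\le C^lw_l^{\eta/2}$, which is summable by (\ref{few}).
\end{proof}

\section{Estimates on the parameter}\label{parameter}

We now show that as the critical orbit approaches $0$, it produces gaps
between marks whose total length is essentially $\ln(1/|x_{m_l}|)$.

\subsection{A parameter chart}

We use Schottky's Theorem in the following form. Let $s$ be holomorphic on a
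disk containing $a$ and omit $0$ and $1$. On a hyperbolic ball of fixed radius
about $a$, a lower bound on $|s(a)|$ gives a lower bound on $|s|$, and $s$ is
uniformly small if $s(a)$ is small.

Let $\rho_l$ be the distance from $0$ to $\partial W_l$. By P4,
$\operatorname{diam}W_l=o(\rho_{l-1})$. Fix $l$ and write $m=m_l$. Let
$\zeta(\lambda)$ be the motion of a point of $\partial W_{l-1}$ closest to
$0$, and put $\tau=\xi_m/\zeta$. A similar normalization is used in
\cite[\S2]{ALS}.

\begin{lemma}\label{chart}
There are $\kappa>0$, $\eps_l\to0$ and radii $R_l$ such that
$\D(a,2R_l)\subset\Lambda_l$, $R_l|\tau'(a)|=\kappa$, and for
$\lambda\in\D(a,R_l)$,
$$
\left|\frac{\tau'(\lambda)}{\tau'(a)}-1\right|\le\frac1{10},\quad
W_l[\lambda]\subset\D(0,\eps_l|\zeta(\lambda)|),\quad
\D(0,4\kappa|\zeta(\lambda)|)\subset W_{l-1}[\lambda].
$$
\end{lemma}

\begin{proof}
Assume first that
\begin{itemize}
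\item[$(*)_l$] $\partial W_{l-1}$ moves holomorphically, avoiding $0$, over a
disk $\Omega$ in which $\Lambda_l$ has hyperbolic diameter at most $1$.
\end{itemize}
Apply Schottky's Theorem to $b(\lambda)/\zeta(\lambda)$, for the other points
$b$ of $\partial W_{l-1}$. We get a universal $\kappa_0>0$ with
$W_{l-1}[\lambda]\supset\D(0,\kappa_0|\zeta(\lambda)|)$ on
$\overline\Lambda_l$. So $|\tau|\ge\kappa_0$ on $\partial\Lambda_l$. By P2
and Rouch\'e's Theorem, $\tau$ has a univalent inverse on $\D(0,\kappa_0)$.
Since $\tau(a)=o(1)$, the Koebe estimates provide $\kappa$ and $R_l$.
Schottky's Theorem on $\D(a,2R_l)$, for $b\in\partial W_l$, provides
$\eps_l$. This proves the lemma under $(*)_l$. Moreover $|\tau|\le\eps_l$ on
$\Delta_l\cap\D(a,R_l)$. As $\Delta_l$ is connected, it has hyperbolic
diameter $o(1)$ in $\Lambda_l$.

It remains to check $(*)_l$, using P3 and P4. If $N_{l-1}>1$, take
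$\Omega=\Delta_{l-1}$, as $\Lambda_l\subset\Pi_{l-1}$. If $N_{l-2}=1$, take
$\Omega=\Delta_{l-2}$, as $\Lambda_l\subset\Delta_{l-1}$. If $N_{l-2}>1$,
then $(*)_{l-1}$ holds by the first case. So $\Delta_{l-1}$ is small in
$\Lambda_{l-1}$, and we take $\Omega=\Lambda_{l-1}$.
\end{proof}

\subsection{Three kinds of gaps}

We will use the following consequence of F1. If an interval has non-regular
endpoints and contains no center of period less than $t$, then it is disjoint
from $\Reg_{t-1}$.

\begin{lemma}\label{gapA}
For $m=m_l$ we have $e_m\le C(|x_m|/\rho_{l-1})\,d_{m-1}$.
\end{lemma}

\begin{proof}
On $\Lambda_l$ the map $f_\lambda^{m-1}$ is conformal near the critical
value, so $\xi_j\ne0$ for $0<j<m$. At the endpoints of $\Lambda_l\cap\R$ the
critical orbit falls on a repelling cycle. Hence $d_{m-1}\ge2R_l$. The unique
zero $p_l$ of $\xi_m$ in $\Lambda_l$ is real by symmetry, and
$e_m=|a-p_l|\le CR_l|\tau(a)|$.
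\end{proof}

The disk $W_l$ may be pinched, so that $\rho_l$ is much smaller than $w_l$.
The next lemma recovers the scales in between. Let $r_l^2$ be the distance
from $x_1$ to $\partial\hat P$, so that $r_l\le\rho_l$. Let $t_l\ge m_l$ be
the first return time of $0$ to $B_{r_l}$.

\begin{lemma}\label{gapB}
If $m_l<t\le t_l$ and $|x_t|\le w_l/2$, then
$e_t\le C(|x_t|/w_l)\,d_{t-1}$.
\end{lemma}

\begin{proof}
Let $x_s$, $m\le s<t$, be a visit to $I_l$, and let $P$ be the entry disk
containing $x_{s+1}$. We claim that $\lambda\notin\overline{P[\lambda]}$ for
$\lambda\in\D(a,2\kappa'R_l)$, where $\kappa'>0$ is a constant.

This is clear if $P$ is disjoint from $\hat P$. Otherwise $P$ and $P^0$ have
hyperbolic diameter $o(1)$ in $\hat P$, by P1 and P4. Since
$|x_{s+1}-x_1|\ge r_l^2$, their hyperbolic distance is bounded below. So
$P'=f^{m-1}(P)$ lies outside $\D(0,c\rho_{l-1})$. Over $\Lambda_l$ the disk
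$P'[\lambda]$ is disjoint from $W_l[\lambda]$ and compactly contained in
$W_{l-1}[\lambda]$. By Schottky's Theorem it avoids
$\D(0,c'|\zeta(\lambda)|)$ for $\lambda\in\D(a,R_l)$. The claim follows if
$\kappa'$ is so small that $|\tau|<c'$ on $\D(a,2\kappa'R_l)$.

Over this disk, each inverse branch of the return map used by the orbit
between times $m$ and $t$ therefore continues holomorphically, as a map of
$\overline{W_l[\lambda]}$ into itself. Let $\psi_\lambda$ be their
composition, so that $\psi_a(x_t)=x_m$. For $z\in\{0,w_l,-w_l\}$ let
$z(\lambda)$ be the motion of $z$, with $0$ fixed, and put
$$
F_z(\lambda)=\tau(\lambda)-\psi_\lambda(z(\lambda))/\zeta(\lambda).
$$
The last term is bounded by $\eps_l$. By Cauchy's estimate,
$|F_z'/\tau'(a)-1|\le1/5$ on $\D(a,\kappa'R_l)$. Also $|F_z(a)|\le2\eps_l$.
So $F_z$ has a unique zero $\lambda_z$ in this disk. It is real by symmetry,
and $|\lambda_z-a|$ is comparable to $|F_z(a)/\tau'(a)|$.

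Let $J$ be the component containing $a$ of the set of real $\lambda$ in this
disk with $\xi_m(\lambda)\in\psi_\lambda(W_l[\lambda]\cap\R)$. On $J$ we have
$|\tau|\le\eps_l$, so $J$ is compactly contained in the disk and its
endpoints are $\lambda_{\pm w_l}$. They are non-regular by P2, and
$\xi_j\ne0$ on $J$ for $0<j<t$. Also $\xi_t(\lambda_0)=0$. Hence
$$
\frac{e_t}{d_{t-1}}\le
\frac{|\lambda_0-a|}{\min|\lambda_{\pm w_l}-a|}\le
C\frac{|\psi_a(x_t)-\psi_a(0)|}{\min|\psi_a(x_t)-\psi_a(\pm w_l)|}
\le C\frac{|x_t|}{w_l},
$$
where the last step uses F2.
\end{proof}

\begin{lemma}\label{gapC}
For $m=m_l$ we have $d_m\le C\gamma_l\,e_m$.
\end{lemma}

\begin{proof}
We may assume that $l$ is narrow and $\gamma_l<1/15$. Let
$D(\lambda)=Df_\lambda^{m-1}(\lambda)$ and $Y=-D\zeta$. On $\D(a,R_l)$ we
have $|\tau|\le2\kappa$. By Lemma \ref{chart} and the Koebe $1/4$ Theorem,
$$
\D\left(\lambda,\frac{\kappa|\zeta|}{2|D|}\right)\subset\hat P[\lambda]
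\subset f_\lambda(W_l[\lambda])\subset\D(\lambda,\eps_l^2|\zeta|^2).
$$
So $|Y|\ge\kappa/(2\eps_l^2)\to\infty$. In particular $\ln|Y|$ is a positive
harmonic function, and $|Y'/Y|\le CR_l^{-1}\ln|Y(a)|$ on $\D(a,R_l/2)$.

Put $\mu=\tau Y=-D\xi_m$, so that $\mu(a)=\mu_l\in[1/5,9/10)$. On the disk
about $a$ of radius $100R_l/(\kappa|Y(a)|)$, the above gives
$\mu'=(1+o(1))\tau'(a)Y(a)$. Thus $\mu$ is a real-symmetric, almost affine
coordinate there, covering $\D(0,50)$ and vanishing at $p_l$.

In the coordinate $u=-D(\lambda)x$ the map $f_\lambda^m$ becomes a map
$G_\mu$. By the Koebe estimates $G_\mu(u)=\mu+u^2+o(1)$ uniformly for complex
$|u|,|\mu|\le10$. Hence $\partial_\mu G_\mu=1+o(1)$ and $G_\mu''=2+o(1)$ for
$|u|,|\mu|\le1$. At $\mu=\mu_l-3\gamma_l>0$ the convex function $G_\mu(u)-u$
is positive at $0$ and negative somewhere in $[0,1]$. Its first zero is an
attracting fixed point of $G_\mu$. So this parameter lies in $\Reg_m$, and
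$d_m/e_m\le(3+o(1))\gamma_l/\mu_l$.
\end{proof}

\subsection{Consequences}

\begin{prop}\label{summable}
If $a\in\FF$ and $\theta(a)<1/2$, then $a$ is summable.
\end{prop}

\begin{proof}
Let $m=m_l$ and $m'=m_{l+1}$. If $t_l\ge m'$, Lemma \ref{gapB} with $t=m'$
gives
$$
d_{m'-1}/e_{m'}\ge c\,|x_m|/|x_{m'}|.
$$
If $t_l=m$, then $|x_m|<\rho_l$, and the same inequality follows from Lemma
\ref{gapA} at level $l+1$. If $m<t_l<m'$, then
$d_{t_l-1}/d_{t_l}\ge c\,w_l/|x_{t_l}|$, by Lemma \ref{gapB} when
$|x_{t_l}|\le w_l/2$ and trivially otherwise. As $|x_{t_l}|<\rho_l$, Lemma
\ref{gapA} then gives
$$
\frac{d_{t_l-1}}{d_{t_l}}\cdot\frac{d_{m'-1}}{e_{m'}}\ge
c\,\frac{|x_m|}{|x_{m'}|}.
$$

Now fix a large $l$ and put
$$
X=\ln\frac1{|x_{m_l}|},\qquad\Gamma=\sum_{k<l}\ln\frac1{\gamma_k},\qquad
T=\ln\frac1{e_{m_l}}.
$$
Multiply the above inequalities over the levels before $l$, and use Lemma
\ref{gapC} at those levels. We find in $[0,T]$ at most $2l$ disjoint open
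intervals without marks, of total length at least $X+\Gamma-Cl$. By
(\ref{few}), for every fixed $L$,
$$
\ell_L(T)\ge X+\Gamma-o(X).
$$
On the other hand, Lemma \ref{shadow}(1), Lemma \ref{sums} and (\ref{Am})
give
$$
T\le\ln|\mu_l|+2X+2\Gamma+o(X).
$$
Choose $\vartheta\in(0,1/2)$ and $L$ such that $\ell_L(T)\le\vartheta T$ for
all large $T$. Then
$$
\vartheta\ln|\mu_l|\ge(1-2\vartheta)(X+\Gamma)-o(X).
$$
So $|\mu_l|\ge w_l^{-(1-2\vartheta)}$ for large $l$, and Lemma \ref{sums}
applies.
\end{proof}

\section{From summability to hyperbolicity}\label{hyperbolicity}

In this section $a\in\FF$ is summable and $\theta(a)<1/2$. Put
$$
s_n=\ln A_n,\qquad E_n=\frac{|D_n|}{A_n},\qquad
j_n=s_{n+1}-s_n=\ln\left(1+\frac{E_n}{|x_n|}\right).
$$
Then $s_n\to\infty$, $E_1=1$ and $E_{n+1}\le2x_n^2\le8$. Given
$\delta_0\in(0,1)$, call the time $n$ \emph{wide} if $E_n\ge\delta_0$, and
\emph{free} if in addition $|x_n|\ge\delta_0$. Let $Z_n$ be the sum of $j_k$
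over the times $k<n$ which are not free. We first show that the free times
carry more than half of $s_n$, and then that this implies the Collet-Eckmann
condition.

\subsection{Preliminaries}

For a segment $y_0,\dots,y_t$ let
$$
\Phi=\sum_{i<t}\frac{|y_i|^{-1/2}}{|Df^{t-i}(y_i)|}.
$$
For $H\ge1$, let $\varphi_H(\delta)$ be the supremum of $\delta^{1/2}\Phi$
over the segments with $y_0,\dots,y_{t-1}\notin B_\delta$ and
$y_t\in B_{H\delta}$. By F3 it is bounded for $\delta$ away from $0$. The
next lemma is a variant of \cite[Proposition 5.6]{S}.

\begin{lemma}\label{phi}
For every $H\ge1$, $\varphi_H(\delta)\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Consider first such a segment with $t\ge1$ and $y_0\in B_{H\delta}$. Fix
$M>H$, let $\delta$ be small, and pull $B_{M\delta}$ back along the segment.
If the pullback at $y_i$, $0<i<t$, contained $0$, the next one would contain
$x_1$ and have length at least $\delta^2$. This contradicts F6. By F6 again,
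the pullback at $y_1$ has length at most $H^2\delta^2$. The Koebe $1/4$
Theorem gives $|Df^t(y_0)|\ge(M-H)/H^2$. As $M$ is arbitrary, these
derivatives are at least some $r(\delta)$ which tends to infinity as
$\delta\to0$.

Cutting a general segment at its visits to $B_{H\delta}$ and summing geometric
series, we get
$$
\varphi_1(\delta)\le\varphi_H(\delta)\le
2H^{-1/2}\varphi_1(H\delta)+2/r(\delta).
$$
With $H=16$ this shows that $\varphi_1\to0$. The general case follows.
\end{proof}

\subsection{Most of the scale is free}

\begin{lemma}\label{free}
There are $\delta_0>0$ and $\vartheta<1/2$ such that $Z_n\le\vartheta s_n$
for all large $n$.
\end{lemma}

\begin{proof}
\emph{Large jumps.} By Lemma \ref{shadow}, $e_{k-1}\ge c/A_k$. By the same
lemma, the holomorphic function
$$
Q_k(\lambda)=\frac{\xi_k(\lambda)-x_k}{D_k(\lambda-a)}
$$
is bounded by $2S_\infty$ on $\D(a,1/(4S_\infty A_k))$. We have
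$Q_k(a)=\sum_{i\le k}1/D_i$. By F5 and the Schwarz Lemma, $|Q_k|\ge c$ on
$\D(a,c/A_k)$ for large $k$. If $j_k$ exceeds a suitable constant, it follows
that $\xi_k$ has a real zero within distance $C|x_k/D_k|$ of $a$. Thus
$e_k\le C/A_{k+1}$.

By F1, at most one component of $\Reg_{k-1}$ on each side of $a$ comes closer
to $a$ than $e_{k-1}$. So $[s_k+C,s_{k+1}-C]$ contains at most two distinct
marks. As $\theta(a)<1/2$, there are $L$ and $\vartheta'<1/2$ with
\begin{equation}\label{large}
\sum_{k<n}\max\{j_k-L,0\}\le\vartheta's_n+C.
\end{equation}

\emph{Small jumps.} Let $\Psi_n=\sum_{k<n}|D_k||x_k|^{-1/2}\le\sqrt2A_n$. Let
$\eps>0$ be small. We claim that if $\delta_0$ is small enough, then every
time $n$ which is not free satisfies
\begin{equation}\label{Psi}
\Psi_n\le\eps|x_n|^{1/2}A_{n+1}.
\end{equation}
Put $\delta=\eps^2|x_n|/16$, so that $\varphi_1(\delta)\le1$. Cut the orbit
$x_1,\dots,x_n$ at its visits to $B_\delta$. A visit $x_i$, together with the
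stretch outside $B_\delta$ just before it, contributes at most
$2|D_i||x_i|^{-1/2}\le2\delta^{1/2}|D_i|/|x_i|$ to $\Psi_n$. Therefore
$$
\Psi_n\le\frac\eps2|x_n|^{1/2}A_n+|D_n|\Phi,
$$
where $\Phi$ refers to the last stretch, which ends at $x_n$. By Lemma
\ref{phi} with $H=32/\eps^2$, there is $\delta_1>0$ such that
$\Phi\le\frac\eps2|x_n|^{-1/2}$ if $|x_n|<\delta_1$. This gives (\ref{Psi})
in that case. If $|x_n|\ge\delta_1$, then $\Phi\le C(\eps)$ by F3. Take
$\delta_0<\delta_1$. Then $E_n<\delta_0$, so
$|D_n|\Phi\le C(\eps)\delta_0A_n$, and (\ref{Psi}) holds for small
$\delta_0$.

Since $1-e^{-j_n}=|D_n|/(|x_n|A_{n+1})$, we deduce from (\ref{Psi}) and
concavity that for non-free $n\ge2$,
$$
\ln\frac{\Psi_{n+1}}{\Psi_n}\ge\ln\left(1+\frac{1-e^{-j_n}}\eps\right)
\ge(1-e^{-j_n})\ln\frac1\eps\ge\frac{\min\{j_n,L\}}{L+1}\ln\frac1\eps.
$$
Summing, and adding (\ref{large}), we get
$$
Z_n\le\left(\vartheta'+\frac{L+1}{\ln(1/\eps)}\right)s_n+C.
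$$
It remains to take $\eps$ small.
\end{proof}

\subsection{Hyperbolicity}

We now use binding periods as in \cite{BC}, but we end them at free times.
The threshold $1/2$ appears because a point at distance $e^{-r}$ from $0$
loses $r$ in logarithmic derivative, and then follows the critical orbit up
to scale $2r$.

\begin{prop}\label{CE}
The parameter $a$ is Collet-Eckmann.
\end{prop}

\begin{proof}
Fix $\delta_0$ and $\vartheta$ as in Lemma \ref{free}, and let
$\eta=(1-2\vartheta)/4$. Note that $j_k\ge c$ at wide times and $j_k\le C$ at
free times. Call a segment \emph{full} if
$$
|y_i|\,|Df^{t-i}(y_i)|\ge\delta_0\quad\text{for all }i<t.
$$
If $k'$ is wide and $k<k'$, then $x_k,\dots,x_{k'}$ is full, by the definition
of $A_{k'}$.

We will choose, in this order, a large $r_0$, a constant $c_0\in(0,1)$ and a
small $\chi\in(0,1)$. The constants $C,c$ do not depend on them. Let
$B=B_{e^{-r_0}}$, and let $c_0$ be the constant given by F3 for $B$. If
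$\chi$ is small, a stretch of $n$ iterates outside $B$ has derivative at
least $c_0e^{\chi n}$. If it ends by entering $B$, its derivative is also at
least $1$, by Lemma \ref{closest}. Decreasing $\chi$, the derivative of such
an entering stretch is at least $e^{\chi n}/2$.

We prove by induction on $t$ that
\begin{equation}\label{full}
|Df^t(y_0)|\ge c_0e^{\chi t}\quad\text{for every full segment.}
\end{equation}
This is trivial for $t=0$. Assume it for all lengths less than $t$.

\emph{Time estimate.} We claim that
\begin{equation}\label{time}
\chi(k-1)\le Z_k+\eta s_k\quad\text{for every wide }k\le t.
\end{equation}
Let $i<i'\le k$ be consecutive wide times, and let $M$ be large depending on
$c_0$. Among the times in $[i,i')$ only $i$ can be free. If $s_{i'}-s_i>M$,
the induction hypothesis gives
$$
\chi(i'-i)\le\ln\frac{|D_{i'}|}{c_0|D_i|}\le Z_{i'}-Z_i+C-\ln c_0
\le Z_{i'}-Z_i+\eta(s_{i'}-s_i).
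$$
If $s_{i'}-s_i\le M$, let $x_p$ be the closest to $0$ of
$x_i,\dots,x_{i'-1}$. By Lemma \ref{closest}, $|D_p|\ge|D_i|$, so
$|x_p|\ge|D_p|/A_{i'}\ge\delta_0e^{-M}$. Also
$|D_{i'}/D_i|\le8e^M/\delta_0$. By F3, $i'-i$ is bounded in terms of $M$.
Since $s_{i'}-s_i\ge c$, we have $\chi(i'-i)\le\eta(s_{i'}-s_i)$ if $\chi$ is
small. Summing from the wide time $1$ gives (\ref{time}).

\emph{Binding.} Let $|y|=e^{-r}$ with $r>r_0$. Let $k=k(y)$ be the last free
time with $A_k\le e^{2r}/4$, and let $k'$ be the next free time. By Lemma
\ref{free},
$$
s_k-Z_k+C\ge s_{k'}-Z_{k'}\ge(1-\vartheta)(2r-\ln4).
$$
As $2(1-\vartheta)=1+4\eta$ and $s_k\le2r$, we get for large $r_0$
\begin{equation}\label{gain}
Z_k+\eta s_k+1\le s_k-r-2\eta r+C\le s_k-r+\ln(\delta_0/2).
\end{equation}
If (\ref{time}) holds for this $k$, then Lemma \ref{shadow}(2) and
(\ref{gain}) give
\begin{equation}\label{bound}
|Df^k(y)|\ge e^{-r}|D_k|\ge\delta_0e^{s_k-r}\ge2e^{\chi k}.
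\end{equation}

Suppose next that $y$ starts a full segment of length $n$, with
$1\le n\le t$ and $n<k$. Then
$\delta_0\le|y||Df^n(y)|\le4e^{-2r}|D_n|\le E_n$, so $n$ is wide. Apply
(\ref{time}) to $n$, and use $Z_n\le Z_k$, $s_n\le s_k\le2r$ and
(\ref{gain}). We get
\begin{equation}\label{cut}
|Df^n(y)|\ge\delta_0e^r\ge2e^{\chi n}.
\end{equation}

\emph{Conclusion.} Decompose a full segment of length $t$ into stretches
outside $B$, possibly empty, alternating with binding periods. A binding
period starts at a point $y\in B$ and has length $k(y)$, except that the last
one may be cut short at time $t$. By (\ref{bound}) and (\ref{cut}), each
binding period compensates the factor $1/2$ of the stretch before it. A final
stretch outside $B$ costs the factor $c_0$. This proves (\ref{full}).

Hence (\ref{time}) holds for all wide $k$, and (\ref{bound}) for all
$y\in B\setminus\{0\}$. The same decomposition, applied to a periodic orbit
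run forever, shows that its Lyapunov exponent is at least $\chi$. We conclude
by F4.
\end{proof}

\section{Main Theorems}

\subsection{Proof of Theorem A}

\subsubsection{Upper bounds}

Let $a\notin\II$ be non-regular with $\theta(a)<1/2$. There is no neutral
cycle, since otherwise $a$ would have finitely many marks by F1, and
$\theta(a)=1$. If $0$ is not recurrent, $a$ is Collet-Eckmann by F3.
Otherwise $a\in\FF$, and $a$ is Collet-Eckmann by Propositions
\ref{summable} and \ref{CE}. Thus
\begin{equation}\label{incl}
\EE\subset\{\theta\ge1/2\}.
\end{equation}
Lemma \ref{dim} gives $\dim_Hh(\EE)\le K^2/(K^2+1)$, and in particular
$\dim_H\EE\le1/2$.

\subsubsection{Lower bound}

As in \cite{L4}, the exponent $1/2$ comes from the quadratic smallness of
renormalization windows. We pass just outside these windows.

Let $\eta=1/10$ and $U=B_\eta$. Fix a large $k$. From
$f_2(-2\cos\alpha)=-2\cos2\alpha$ we find $M\ge c\,2^k$ intervals in
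$(\eta/2,\eta)$, with disjoint closures, which $f_2^k$ maps diffeomorphically
onto $(-1,1)$ with $2^{k-1}<|Df_2^k|<2^{k+1}$. Here $c$ does not depend on
$k$. We work in a small neighborhood of $a=2$, where these branches persist
and stay a definite distance apart as $a$ varies. Let $V_1,\dots,V_M$ be the
preimages of $\overline U$ under them.

A pair $(\omega,n)$ is \emph{admissible} if $\omega$ is a compact parameter
interval, $\xi_n(\omega)=\overline U$, and $\xi_i\ne0$ on $\omega$ for
$0<i<n$. Such pairs exist arbitrarily near $2$. Indeed the largest zeros
$p_n$ of $\xi_n$ increase to $2$, and $\xi_n$ goes from $p_{n-1}$ to $-2$ on
$[p_{n-1},2]$.

\emph{Ordinary step.} By the Intermediate Value Theorem, an admissible pair
$(\omega,n)$ has $M$ admissible children $(\omega_i,n+k)$, with
$\omega_i\subset\omega$ and $\xi_n\in V_i$ on $\omega_i$. Let
$H=4^k+\sup_\omega|\xi_n'|$. The children are at distance at least $c_k/H$
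from each other, and the step multiplies $H$ by at most $2^{k+1}$.

\emph{Deep step.} Let $(\omega,m)$ be obtained from a fixed admissible pair
by $j$ ordinary steps, with $j$ large. Constants may now depend on the fixed
pair and on $k$, but not on $j$. For $a\in\omega$, the map $f^{m-1}$ sends an
interval around $x_1$ diffeomorphically onto $(-1,1)$, and
$$
D^-:=2^{(k-1)j}/C\le|D_m|\le C2^{(k+1)j}=:D^+.
$$
For large $j$ we have $D^+\le(\eta D^-/2)^2$. Restrict to a subinterval of
$\omega$ which $\mu=-D_m\xi_m$ maps onto $[4,2\cdot12^4]$. Let $T$ be the
component of $f^{-m}(U)$ containing $0$. On $T$ we have
$|\partial_af_a^m|\le CD^+$. By the Koebe estimates, in the coordinate
$u=-D_mx$ the map $f^m|_T$ becomes a map $G$ with
$$
\mu+u^2/2\le G(u)\le\mu+2u^2,\qquad|G'(u)|\le4|u|.
$$
While they are defined, the points $u_i=G^i(0)$ increase and satisfy
$$
2(\mu/2)^{2^{i-1}}\le u_i\le(3\mu)^{2^{i-1}}/3.
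$$

Let $N=O(\ln j)$ be maximal with $12^{2^{N-1}}<\eta D^-/2$. When $\mu=4$, the
points $u_1,\dots,u_N$ are defined and $|x_{Nm}|<\eta/2$. When
$\mu=2\cdot12^4$, they cannot all correspond to points of $U$, because
$12^{2^{N+1}}\ge D^+$. So there is a subinterval on which they are defined
and which $|\xi_{Nm}|$ maps onto $[\eta/2,\eta]$. Using the branch
$\pm V_1$, we find in it an admissible pair $(\omega',Nm+k)$.

Since $u_i\le2u_{i+1}/u_i$ and $u_N\le D^+$, the chain rule gives
$$
|\xi_{Nm}'|\le CND^+\prod_{i<N}4u_i\le CN8^N(D^+)^2.
$$
So the new pair has $H\le2^{2(k+2)j}$ if $j$ is large. On $\omega'$ we have
$|D_{m+1}|=2\mu\le4\cdot12^4$.

\emph{The Cantor set.} Start from an admissible pair. Perform $j_1$ ordinary
steps, then a deep step on each resulting pair, then $j_2$ ordinary steps, and
so on, with $j_i\to\infty$ fast enough for the above to apply. After a total
of $q$ ordinary steps there are $M^q$ intervals, at mutual distance at least
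$c\,2^{-2(k+2)q}$. Give them equal mass. By the mass distribution principle,
the limit set has dimension at least
$$
\frac{\ln M}{2(k+2)\ln2},
$$
which tends to $1/2$ as $k\to\infty$.

Let $a$ belong to the limit set. Then $\liminf|D_n|<\infty$, so $a$ is not
Collet-Eckmann. The critical point is recurrent and not periodic, so $a$ is
not regular. The critical orbit spends arbitrarily long stretches outside a
fixed neighborhood of $0$. This is impossible for $a\in\II$, where $0$ has
arbitrarily small periodic neighborhoods. So the limit set lies in $\EE$, and
$\dim_H\EE\ge1/2$. \qed

\subsection{Proof of Theorem B}

The criterion is (\ref{incl}). If it held with a constant $t\in(1/2,1)$, then
Lemma \ref{dim} with $K=1$ would give $\dim_H\EE\le1-t<1/2$. This contradicts
Theorem A. \qed

\end{document}
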